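\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rad}{rad}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\mA}{\mathcal A}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Fp}{\widehat F_p}

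\begin{document}

\title{On the bounded cohomology of profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that every bounded cohomology class of a finitely generated free group extends, with the same norm, to the profinite, pro-$p$, pronilpotent and Malcev completions, regarded as abstract groups. In particular a compact group, even a product of finite $p$-groups, can have infinite dimensional second bounded cohomology. Furthermore, if $H_2(G;\BQ)=0$, then finitely many elements that are independent in $H_1(G;\BQ)$ generate a subgroup that is isometrically embedded for stable commutator length. \end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is the bounded cohomology $H^*_b(G)$, with real coefficients, of groups $G$ that are inverse limits of finite or nilpotent groups. All groups are given the discrete topology, so no continuity or measurability is asked of a cochain.

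Bounded cohomology vanishes in positive degrees for amenable groups \cite{Jo}, \cite{Gr}. At the other extreme lies a free group $F$ of finite rank $r\ge 2$. Brooks \cite{Br} and Mitsumatsu \cite{Mi} showed in the early 1980's that $H^2_b(F)$ is infinite dimensional, and in 1997 Soma \cite{So} did the same for $H^3_b(F)$. The classes of degree two come from quasimorphisms, and by work of Bavard \cite{Ba} they compute the stable commutator length $\scl$.

The pro-$p$ completion $\Fp$ contains $F$, but it is assembled from finite groups, and in degree two the known facts make it resemble an amenable group. Each element of its commutator subgroup is a product of $r$ commutators \cite[Chapter 1]{DDMS}. In 2007 Nikolov and Segal \cite{NS} proved a bound of this kind for all topologically finitely generated profinite groups. Thus $\scl$ vanishes on the commutator subgroups of these groups, and no nontrivial quasimorphism of $F$ extends to $\Fp$. On the other hand completions have a great deal of ordinary second homology. Bousfield \cite{Bo} discovered this in 1977 for the pronilpotent completion $\widehat F_{nil}$, and Ivanov and Mikhailov \cite{IM} showed that $H_2(\Fp;\BZ/p)$ is uncountable. Very recently Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM} showed that $\widehat F_{nil}$ has cohomological dimension two and that its finitely generated subgroups are hyperbolic.

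These results leave open whether any of this homology is detected by a bounded class, and more generally whether a compact group can have $H^2_b\neq 0$ at all. We know of no earlier example. A related question is whether the vanishing of $H^2_b$ passes to products and inverse limits. Fournier-Facio, L\"oh and Moraschini \cite{FLM} proved that it passes to directed unions.

We prove two theorems, the first of which answers these questions.

\begin{theorem}\label{main} Let $F$ be a free group of finite rank and let $G$ be its profinite, pro-$p$, pronilpotent or Malcev completion. Then for every $n$ the restriction map $H^n_b(G)\to H^n_b(F)$ is onto and has a linear section that preserves the seminorm. The same holds for the diagonal embedding of $F$ in a suitable countable product of finite $p$-groups. In particular, if $F$ is nonabelian, then $H^2_b(G)$ and $H^3_b(G)$ are infinite dimensional for each of these groups. \end{theorem}

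\begin{theorem}\label{stallings} Let $F$ be a free group of finite rank, let $G$ be any group with $H_2(G;\BQ)=0$ and let $f:F\to G$ be injective on $H_1(\,\cdot\,;\BQ)$. Then

\smallskip i) $f^*:H^n_b(G)\to H^n_b(F)$ has a linear section that preserves the seminorm, for every $n$,

\smallskip ii) every quasimorphism of $F$ is the pull back of a quasimorphism of $G$ with the same defect, and

\smallskip iii) $\scl_G(f(w))=\scl_F(w)$ for every $w\in F$. \end{theorem}

\begin{remark} In 1965 Stallings \cite{St} showed that such an $f$ is injective, and Theorem \ref{stallings} is a quantitative form of his result. No finiteness condition is imposed on $G$. Earlier isometric embeddings for $\scl$ include random homomorphisms between free groups, by Calegari and Walker \cite{CW}, and inclusions of homologically injective subsurfaces, by Marchand \cite{Ma}. \end{remark}

Two obstacles stand in the way of extending a bounded cocycle from $F$ to $\Fp$. The first is uniformity. By compactness it is enough to extend to each finitely generated group $\Pi$ with $F\le\Pi\le\Fp$, provided that the norm of the extension does not depend on $\Pi$. The extension theorems for hyperbolically embedded subgroups \cite{HO}, \cite{FPS}, where they apply, give constants that do depend on $\Pi$. A retraction $\Pi\to F$ would give the constant 1. The second obstacle is that in general there is none, since an element of enormous commutator length in $F$ may be a product of $r$ commutators in $\Pi$.

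What we find instead is an infinite cyclic cover of a finite cover of $\Pi$ in which every compact piece retracts to $F$, compatibly with all the lifts of $F$ at once. Such a cover has pieces with proportionally tiny boundary, and averaging over them costs nothing in norm. The cover comes from Kielak's theorem on Novikov homology \cite{Ki}. The retraction comes from Dicks' theorem on splitting augmentation ideals \cite{Di}. To pass from one to the other we use a device from \cite[\S2]{IIKM}, which is to expand a derivation as a Laurent series in both directions and to splice together the two finite halves. There it is used to make the kernel of a map to $\BZ$ act on a tree.

In \S1 we fix notation and state the results that we quote. In \S2 we show that Kielak's theorem applies to finitely generated subgroups of the Malcev completion. In \S3 we extend the Fox derivatives of $F$ over the cyclic cover, and in \S4 we turn them into retractions. Theorems \ref{main} and \ref{stallings} are proved in \S5. Applications to the Gromov norm, homology localization and wild links are in \S6, and some problems are in \S7.

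\section{Definitions and standard facts}

Throughout, $F$ is the free group on $a_1,\cdots,a_r$, where $r\ge1$, and $k$ is a field of characteristic zero. Modules are left modules, and matrices act on row vectors from the right. The augmentation ideal of $\BQ[G]$ is denoted $I(G)$. A \emph{derivation} from $G$ to a $G$-module is a map $\delta$ with $\delta(gh)=\delta(g)+g\delta(h)$. Derivations into a $\BQ[G]$-module correspond to $\BQ[G]$-linear maps from $I(G)$, via $g-1\mapsto\delta(g)$.

\begin{definition} Let $C^n_b(G)$ be the space of bounded functions $G^{n+1}\to\BR$ that are invariant under the diagonal left action of $G$, with the supremum norm and the usual homogeneous coboundary $d$. Its cohomology is $H^n_b(G)$, which inherits a seminorm. A function $\phi:G\to\BR$ is a \emph{quasimorphism} if its \emph{defect} $\sup|\phi(g)+\phi(h)-\phi(gh)|$ is finite. We identify $\phi$ with the invariant cochain $(x,y)\mapsto\phi(x^{-1}y)$, so that the defect is $\|d\phi\|$. \end{definition}

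\begin{remark}\label{bavard} For $g\in[G,G]$ let $|g|_G$ be the infimum of the $\ell^1$-norms of real bar 2-chains with boundary $g$. By the Hahn--Banach theorem, $|g|_G$ is the supremum of $\phi(g)$ over all quasimorphisms $\phi$ of defect at most 1. Bavard \cite{Ba} showed that $4\scl_G(g)=\lim_{n\to\infty}|g^n|_G/n$. See also \cite[\S2.5]{Ca}. If $g$ has infinite order in $H_1(G;\BZ)$, then $\scl_G(g)=\infty$. \end{remark}

\begin{notation} Let $\mA=k\langle\langle X_1,\cdots,X_r\rangle\rangle$ be the ring of noncommutative power series and $\fm$ its augmentation ideal. Let $\mL\subset\fm$ be the closed Lie algebra generated by the $X_i$'s and let $M_k=\exp(\mL)$. We view $F$ as a subgroup of $M_k$ by the Magnus embedding $a_i=e^{X_i}$. The group $M_\BQ$ is the \emph{Malcev completion} of $F$.

Let $M_k^c$ be the quotient of $M_k$ obtained by discarding terms of degree $>c$. It is a unipotent group over $k$, the map $M_k^{c+1}\to M_k^c$ is a central extension by a $k$-vector space, and $M_k=\varprojlim M^c_k$. In particular all subgroups of $M_k$ are residually torsion-free nilpotent. \end{notation}

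\begin{definition} Since $a_i-1$ is a unit times $X_i$, the elements $a_i-1$ are a basis of the left $\mA$-module $\fm$. For $g\in M_k$ define the \emph{Fox derivative} $\partial g=(\partial_1g,\cdots,\partial_rg)\in\mA^r$ by $g-1=\sum_i\partial_ig\,(a_i-1)$. The map $\partial$ is a derivation. \end{definition}

\begin{lemma}\label{maps} Let $f:F\to G$ be one of the maps in Theorem \ref{main} or Theorem \ref{stallings}. Then for $k=\BQ$ or $k=\BQ_p$ there is a homomorphism $q:G\to M_k$ such that $q\circ f$ is the inclusion. \end{lemma}

\begin{proof} For the Malcev and pronilpotent completions this is clear. A finitely generated subgroup of the unipotent group $M^c_{\BQ_p}$ has compact closure, and this closure is a pro-$p$ group. Hence the maps $F\to M^c_{\BQ_p}$ extend compatibly to $\Fp$. The profinite completion maps to $\Fp$.

Now write $\Fp=\varprojlim P_j$ for a sequence of finite $p$-groups $P_j$, let $G=\prod_jP_j$ and fix a nonprincipal ultrafilter on the indices. Given $(x_j)\in G$ and $i$, take the limit along the ultrafilter of the images of the $x_j$'s in $P_i$. These limits define a homomorphism $G\to\Fp$ that is the identity on $F$.

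Finally let $f$ be as in Theorem \ref{stallings}, and suppose that $G\to M^c_\BQ$ has been constructed and agrees with the natural map on $F$. Let $V$ be the kernel of $M^{c+1}_\BQ\to M^c_\BQ$. Since $H^2(G;V)=\Hom(H_2(G;\BQ),V)=0$, there is a lift to $M_\BQ^{c+1}$. On $F$ it differs from the natural map by a homomorphism $F\to V$. By hypothesis that homomorphism extends to $G$, and we use the extension to correct the lift. \end{proof}

We will use the following properties of Linnell's skew field.

\begin{theorem}\label{linnell} (Linnell \cite{Li}, Schick \cite{Sc1}, \cite{Sc2}; see \cite[Chapters 10 and 13]{Lu}) Let $\Pi$ be a countable residually torsion-free nilpotent group. The division closure $D(\Pi)$ of $\BQ[\Pi]$ in the algebra of operators affiliated to the group von Neumann algebra is a skew field, and the following hold.

\smallskip i) If $\Pi$ is solvable, then $\BQ[\Pi]$ is a left and right Ore domain with field of fractions $D(\Pi)$.

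\smallskip ii) If $U$ is normal of finite index in $\Pi$, then $D(\Pi)=D(U)\otimes_{\BQ[U]}\BQ[\Pi]$.

\smallskip iii) If $\Pi=K\rtimes\langle t\rangle$ with $t$ of infinite order, then $D(\Pi)$ is the Ore field of fractions of the twisted Laurent polynomial ring $D(K)[t^{\pm1}]$. Hence it embeds in both of the twisted Laurent series fields $D(K)((t))$ and $D(K)((t^{-1}))$.

\smallskip iv) Let $N_1\ge N_2\ge\cdots$ be normal subgroups with trivial intersection such that each $\Pi/N_j$ is solvable and residually torsion-free nilpotent. Then the rank over $D(\Pi)$ of a finite matrix over $\BQ[\Pi]$ is the limit of the ranks of its images over $D(\Pi/N_j)$. \end{theorem}

\begin{definition} (Agol \cite{Ag}) A group $\Pi$ is \emph{RFRS} if it has normal subgroups of finite index $\Pi=\Pi_0\ge\Pi_1\ge\cdots$, with trivial intersection, such that $\Pi_{i+1}$ contains the kernel of $\Pi_i\to H_1(\Pi_i;\BQ)$ for all $i$. \end{definition}

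\begin{definition}\label{height} Let $U$ have finite index in $\Pi$ and let $\psi:U\to\BZ$ be onto with kernel $K$. Choose representatives $s$ for the cosets $Us$ and define the \emph{height} $\hgt:\Pi\to\BZ$ by $\hgt(us)=\psi(u)$. Left multiplication by $K$ preserves height. Right multiplication by a fixed $g\in\Pi$ changes height by a bounded amount, since if $sg=u's'$, then $\hgt(usg)=\hgt(us)+\psi(u')$.

Let $N^+$ (resp. $N^-$) be the space of formal $\BQ$-linear combinations of elements of $\Pi$ that have only finitely many terms below (resp. above) any given height. If $t\in U$ has $\psi(t)=1$, then $N^\pm=\BQ[K]((t^{\pm1}))\otimes_{\BQ[U]}\BQ[\Pi]$. These are the \emph{Novikov modules} of $(U,\psi)$. They are left $\BQ[U]$-modules and right $\BQ[\Pi]$-modules. \end{definition}

\begin{theorem}\label{kielak} (Kielak \cite{Ki}) Let $\Pi$ be a nontrivial finitely generated RFRS group and $A$ an $m\times m$ matrix over $\BQ[\Pi]$ that is invertible over $D(\Pi)$. Then there exist a normal subgroup $U$ of finite index and an epimorphism $\psi:U\to\BZ$ such that right multiplication by $A$ is bijective on both $(N^+)^m$ and $(N^-)^m$. \end{theorem}

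\begin{remark} This is \cite[Theorem 5.2]{Ki} for the two term chain complex with differential $A$. That theorem provides a subgroup $U$ of finite index and a nonempty open subset of $H^1(U;\BR)$, invariant under nonzero scalars, on which the Novikov homology vanishes. Take $\psi$ to be a primitive integral class in this set. Passing to the normal core of $U$ does not change $N^\pm$. \end{remark}

\begin{theorem}\label{dicks} (Dicks \cite{Di}; see \cite[\S IV.6]{DD}) Let $G$ be a finitely generated torsion-free group and $H$ a subgroup. If $\BQ[G]I(H)$ is a direct summand of the $\BQ[G]$-module $I(G)$, then $H$ is a free factor of $G$. \end{theorem}

\begin{corollary}\label{dual} Let $G$ be a torsion-free group and $h_1,\cdots,h_n\in G$. Suppose that there are derivations $\delta_1,\cdots,\delta_n:G\to\BQ[G]$ such that $(\delta_j(h_i))$ is the identity matrix. If $G_0\le G$ is finitely generated and contains the $h_i$'s, then they freely generate a free factor of $G_0$. In particular a homomorphism on $G_0$ can be prescribed arbitrarily on $h_1,\cdots,h_n$. \end{corollary}

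\begin{proof} Restrict each $\delta_j$ to $G_0$ and compose with the $\BQ[G_0]$-linear projection $\BQ[G]\to\BQ[G_0]$. This gives a left inverse for the map $\BQ[G_0]^n\to I(G_0)$ that takes the $i$'th basis vector to $h_i-1$. The image of that map is $\BQ[G_0]I(H)$, where $H=\langle h_1,\cdots,h_n\rangle$, so $H$ is a free factor by Theorem \ref{dicks}. Also $\BZ[H]^n\to\BZ[H]$ is injective. Its kernel is the abelianization of the free group of relations among the $h_i$'s, so there are no relations. \end{proof}

\section{Finitely generated subgroups of $M_k$ are RFRS}

In this section and the next two, $\Pi$ is a finitely generated subgroup of $M_k$. We approximate $\Pi$ by solvable quotients and climb from each one to the next with the Fox derivative.

\begin{definition} For a finitely generated group $G$ let $G_0=G$ and let $G_{i+1}$ be the kernel of $G_i\to (H_1(G_i;\BZ)/\text{torsion})\otimes\BZ/(i+1)!$. These subgroups are characteristic and have finite index. Define $\rad(G)=\cap_iG_i$. \end{definition}

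\begin{remark}\label{radical} If $\rad(G)=1$, then $G$ is RFRS. A homomorphism $G\to G'$ of finitely generated groups takes $G_i$ into $G'_i$ and hence $\rad(G)$ into $\rad(G')$. Any homomorphism $\chi$ from $G_i$ to a $\BQ$-vector space kills $\rad(G)$, because $\chi(G_i)$ is finitely generated free abelian and $\chi(G_{j+1})\subset(j+1)!\,\chi(G_i)$ for all $j\ge i$. \end{remark}

\begin{lemma}\label{kills} Let $G\to\Lambda$ be a homomorphism of finitely generated groups with $\rad(\Lambda)=1$. Then every derivation $\delta:G\to\BQ[\Lambda]$ vanishes on $\rad(G)$. \end{lemma}

\begin{proof} The subgroup $G_i$ acts trivially on $\BQ[\Lambda/\Lambda_i]$, so $\delta$ induces a homomorphism $G_i\to\BQ[\Lambda/\Lambda_i]$. By Remark \ref{radical}, if $g\in\rad(G)$, then $\delta(g)$ dies in $\BQ[\Lambda/\Lambda_i]$ for every $i$. The finite support of $\delta(g)$ injects into $\Lambda/\Lambda_i$ for $i$ large, hence $\delta(g)=0$. \end{proof}

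\begin{notation} Let $\mL^{(0)}=\mL$ and let $\mL^{(j+1)}$ be the closure of $[\mL^{(j)},\mL^{(j)}]$. These ideals have trivial intersection. Let $\fa_j$ be the closed two sided ideal of $\mA$ generated by $\mL^{(j)}$ and let $\mA_j=\mA/\fa_j$. Let $\Lambda(j)=\Pi/(\Pi\cap\exp\mL^{(j)})$, which is the image of $\Pi$ in $\mA_j$. It is solvable and residually torsion-free nilpotent, and $\Lambda(0)=1$. \end{notation}

\begin{lemma}\label{magnus} i) $\mA_j$ is a domain and the natural map $\BQ[\Lambda(j)]\to\mA_j$ is injective.

\smallskip ii) If $g\in\exp\mL^{(j)}$, then $\partial g$ vanishes in $\mA_j^r$ if and only if $g\in\exp\mL^{(j+1)}$. \end{lemma}

\begin{proof} The ring $\mA_j$ is the completion by degree of the enveloping algebra of a graded Lie algebra, namely the free solvable one of derived length $j$. The enveloping algebra is a domain, so comparing lowest terms shows that $\mA_j$ is one too. The elements of $\Lambda(j)$ are group-like for the coproduct of $\mA_j$, and distinct group-like elements are linearly independent. This proves i).

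For ii), note that $\partial g\in\fa_j^r$ exactly when $g-1$ lies in the closed ideal $\fa_j\fm=\oplus_i\fa_jX_i$. If $g=e^x$ with $x\in\mL^{(j)}$, then $g-1\equiv x$ modulo $\fa_j\fm$. Finally $\mL^{(j)}\cap\fa_j\fm=\mL^{(j+1)}$. This is the Magnus embedding theorem for Lie algebras \cite{Sh}, applied in each degree. \end{proof}

\begin{proposition}\label{rfrs} $\Pi$ is RFRS. \end{proposition}

\begin{proof} By Remark \ref{radical} it suffices to show that $\rad(\Lambda(j))=1$ for all $j$. Assume this for $j$ and let $g\in\rad(\Lambda(j+1))$. Then $g$ is trivial in $\Lambda(j)$. By Lemma \ref{magnus} ii), $\partial$ induces a derivation $\bar\partial:\Lambda(j+1)\to\mA_j^r$, and we need to show that $\bar\partial g=0$.

Let $W$ be the $\BQ[\Lambda(j)]$-submodule of $\mA_j^r$ spanned by the values of $\bar\partial$. It is spanned by the values on a finite generating set, and it is torsion-free by Lemma \ref{magnus} i). By Theorem \ref{linnell} i) it embeds in $D(\Lambda(j))^n$ for some $n$. Multiplying on the right by a common denominator of the coordinates of its generators, we embed $W$ in $\BQ[\Lambda(j)]^n$. Now apply Lemma \ref{kills} to each coordinate. \end{proof}

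\section{Extending the Fox derivatives over a cyclic cover}

From now on assume that $F\le\Pi$. Let $R=\BQ[\Pi]$ and $D=D(\Pi)$, and let $e_1,\cdots,e_r$ be the standard basis of $R^r$. The goal of this section is the following.

\begin{proposition}\label{linear} There exist a subgroup $U$ of finite index in $\Pi$, an epimorphism $\psi:U\to\BZ$ with kernel $K$, and a $\BQ[K]$-linear map $\lambda:I(\Pi)\to R^r$ such that
$$\lambda(x(a_i-1))=xe_i\qquad\text{for all }x\in\Pi\text{ and }1\le i\le r.$$ \end{proposition}

\noindent\emph{Idea of Proof}: The Fox derivative is a map of this kind, except that its values are power series. We first trade it for one with values in $D^r$. After passing to a subgroup of finite index, these values can be expanded as series that are finite below each height, and also as series that are finite above each height. Following \cite{IIKM}, we keep the lower half of the first expansion and the upper half of the second. The result is a finite sum, and equivariance under $K$ survives.\vskip8pt

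\begin{notation} Let $a_1,\cdots,a_r,g_1,\cdots,g_m$ generate $\Pi$, where $m\ge1$. Let $\mJ$ be the kernel of the surjection
$$R^r\oplus R^m\to I(\Pi),\qquad (x,y)\mapsto\sum_ix_i(a_i-1)+\sum_ly_l(g_l-1),$$
and let $D\mJ$ be its span in $D^r\oplus D^m$. \end{notation}

\begin{lemma}\label{independent} The projection $D\mJ\to D^m$ is injective. \end{lemma}

\begin{proof} Let $(B|A)$ be a finite matrix whose rows lie in $\mJ$, where $B$ has $r$ columns and $A$ has $m$ columns. It suffices to show that $A$ and $(B|A)$ have the same rank over $D$.

Let $C$ be the $m\times r$ matrix $(\partial_ig_l)$ over $\mA$. Since the $a_i-1$ are a basis of $\fm$, the images of $A$ and $B$ over $\mA$ satisfy $B+AC=0$. The same then holds over $\mA_j$. By Lemma \ref{magnus} i), a row vector over $\BQ[\Lambda(j)]$ that annihilates $A$ also annihilates $B$. Clearing denominators, we see that $A$ and $(B|A)$ have the same rank over $D(\Lambda(j))$. Now let $j\to\infty$ and use Theorem \ref{linnell} iv). \end{proof}

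\noindent\emph{Proof of Proposition \ref{linear}}. Choose elements of $\mJ$ that form a basis of $D\mJ$. By Lemma \ref{independent} their projections to $D^m$ are independent. Adjoining suitable standard basis vectors of $0\oplus R^m$, we obtain an $m\times(r+m)$ matrix $(B|A)$ over $R$ such that $A$ is invertible over $D$ and $\mJ$ lies in the $D$-span of the rows. By Proposition \ref{rfrs} we can apply Theorem \ref{kielak} to $A$. Let $U$, $\psi$, $K$, $t$ and $N^\pm$ be as in that theorem and Definition \ref{height}. Define
$$\lambda^\pm:R^r\oplus R^m\to(N^\pm)^r,\qquad\lambda^\pm(x,y)=x-z^\pm B,$$
where $z^\pm\in(N^\pm)^m$ is the unique solution of $z^\pm A=y$. Both maps are $\BQ[U]$-linear.

\vskip8pt
\noindent\emph{Step 1}. The maps $\lambda^\pm$ vanish on $\mJ$.

\vskip8pt
\noindent\emph{Proof of Step 1}. Let $L^\pm=D(K)((t^{\pm1}))\otimes_{\BQ[U]}R$. By Theorem \ref{linnell} ii) and iii) it contains both $D$ and $N^\pm$ as right $R$-submodules, compatibly with their copies of $R$. In a basis of coset representatives, right multiplication by $A$ is given by a square matrix over $\BQ[U]$. This matrix is invertible over $\BQ[K]((t^{\pm1}))$, so $A$ acts bijectively on $(L^\pm)^m$. If $(x,y)\in\mJ$, then $(x,y)=z(B|A)$ for some $z\in D^m$. Since $zA=y=z^\pm A$ we have $z=z^\pm$ in $(L^\pm)^m$, and therefore $x=z^\pm B$.\qed

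\vskip8pt
\noindent\emph{Step 2}. Construction of $\lambda$.

\vskip8pt
By Step 1 we may regard $\lambda^\pm$ as defined on $I(\Pi)$. If $\xi$ is a formal combination of elements of $\Pi$, let $\xi_{<0}$ (resp. $\xi_{\ge0}$) be the sum of its terms of negative (resp. nonnegative) height, and apply these operations to vectors coordinatewise. They are $\BQ[K]$-linear, since $K$ preserves height. Define
$$\lambda(v)=\lambda^+(v)_{<0}+\lambda^-(v)_{\ge0}.$$
By the definition of $N^\pm$ both summands are finite sums, so $\lambda(v)\in R^r$. If $v=x(a_i-1)$, then $\lambda^+(v)=\lambda^-(v)=xe_i$, and hence $\lambda(v)=xe_i$.\qed

\section{Almost retractions}

In this section we pass from modules to groups.

\begin{definition} Let $S\subset M_k$ be finite, $\Pi=\langle F,S\rangle$ and $\epsilon>0$. An \emph{$(S,\epsilon)$-retraction} consists of a right $\Pi$-set $\Omega$, a finite nonempty subset $\Omega_0$ and a map $\beta:\Omega_0\times S\to F$ such that

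\smallskip i) $|\Omega_0g\setminus\Omega_0|\le\epsilon|\Omega_0|$ for all $g\in S$,

\smallskip ii) $\beta(\omega,gh)=\beta(\omega,g)\beta(\omega g,h)$ whenever $g,h,gh\in S$ and $\omega,\omega g\in\Omega_0$, and

\smallskip iii) $\beta(\omega,w)=w$ for all $\omega\in\Omega_0$ and $w\in S\cap F$. \end{definition}

\begin{remark} A retraction $\Pi\to F$ gives an example in which $\Omega$ is a point. Note that there is no bound on the lengths of the words $\beta(\omega,g)$. None will be needed, since these words will only be fed to bounded functions. \end{remark}

\begin{proposition}\label{almost} An $(S,\epsilon)$-retraction exists for every finite $S\subset M_k$ and every $\epsilon>0$. \end{proposition}

\begin{proof} Apply Proposition \ref{linear} to $\Pi=\langle F,S\rangle$ and let $\Omega=K\backslash\Pi$. Height descends to $\Omega$, and exactly $[\Pi:U]$ points have each given height. Each $g\in S$ changes height by a bounded amount. Hence i) holds if $\Omega_0$ consists of the points with height in a sufficiently long interval. Fix such an $\Omega_0$.

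Choose a representative $\sigma_\omega\in\Pi$ of each coset $\omega\in\Omega$. Let $G$ be the free product of $K$ with the free group on symbols $t_\omega$, $\omega\in\Omega$. It is torsion-free. Define $\tau:\Pi\to G$ by $\tau(\kappa\sigma_\omega)=\kappa t_\omega$ for $\kappa\in K$. Since $\tau(\kappa x)=\kappa\tau(x)$, the formula
$$\alpha(Kx,g)=\tau(x)^{-1}\tau(xg)$$
gives a well defined map $\alpha:\Omega\times\Pi\to G$, and
\begin{equation}\label{cocycle}\alpha(\omega,gh)=\alpha(\omega,g)\,\alpha(\omega g,h).\end{equation}
Let $h_{\omega,i}=\alpha(\omega,a_i)$.

We show that the elements $h_{\omega,i}$ have dual derivations. The $\BQ[K]$-module $R^r$ is free on the elements $\sigma_\omega e_i$. Thus $P=\BQ[G]\otimes_{\BQ[K]}R^r$ contains $R^r$ and is a free $\BQ[G]$-module on the same elements. The map $\kappa\mapsto\lambda(\kappa-1)$ is a derivation $K\to P$. Since $G$ is a free product, it extends to a derivation $\delta:G\to P$ with $\delta(t_\omega)=\lambda(\sigma_\omega-1)$. If $x=\kappa\sigma_\omega$, then
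$$\delta(\tau(x))=\lambda(\kappa-1)+\kappa\lambda(\sigma_\omega-1)=\lambda(x-1).$$
Every derivation satisfies $\delta(u^{-1}v)=u^{-1}(\delta(v)-\delta(u))$, so
$$\delta(h_{\omega,i})=t_\omega^{-1}\lambda(\sigma_\omega a_i-\sigma_\omega)=t_\omega^{-1}\cdot\sigma_\omega e_i.$$
These elements again form a basis of $P$. The coordinates of $\delta$ in this basis are derivations $G\to\BQ[G]$ dual to the $h_{\omega,i}$'s.

By \eqref{cocycle}, if $w\in F$, then $\alpha(\omega,w)$ is obtained from the word $w$ by replacing each letter $a_i^{\pm1}$ with some $h_{\omega',i}^{\pm1}$. Let $E$ be the finite set of $h_{\omega',i}$'s that occur in this way for $\omega\in\Omega_0$ and $w\in S\cap F$. Let $G_0$ be generated by $E$ and $\alpha(\Omega_0\times S)$. By Corollary \ref{dual} there is a homomorphism $\rho:G_0\to F$ with $\rho(h_{\omega',i})=a_i$ for all $h_{\omega',i}\in E$. Define $\beta=\rho\circ\alpha$ on $\Omega_0\times S$. Then ii) follows from \eqref{cocycle} and iii) follows from the choice of $E$. \end{proof}

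\section{Bounded classes extend to the completions}

\begin{theorem}\label{chain map} There is a chain map $T:C^*_b(F)\to C^*_b(M_k)$ of norm at most 1 such that the restriction of $Tc$ to $F$ equals $c$ for every $c$. \end{theorem}

\begin{proof} For each pair $(S,\epsilon)$ fix an $(S,\epsilon)$-retraction. Given $c\in C^n_b(F)$ and $g_0,\cdots,g_n\in S$ define
$$T_{S,\epsilon}c\,(g_0,\cdots,g_n)=\frac1{|\Omega_0|}\sum_{\omega\in\Omega_0}c(\beta(\omega,g_0),\cdots,\beta(\omega,g_n)),$$
and let $T_{S,\epsilon}c$ be zero on the other tuples of elements of $M_k$. Direct the pairs by letting $S$ increase and $\epsilon$ decrease. Choose an ultrafilter containing all the tails of this directed set, and let $Tc$ be the pointwise limit of $T_{S,\epsilon}c$ along it. Then $T$ is linear and $\|Tc\|\le\|c\|$.

On tuples from $S$ the map $T_{S,\epsilon}$ commutes with the homogeneous coboundary, so $Td=dT$. By property iii), $T_{S,\epsilon}c=c$ on tuples from $S\cap F$, so $Tc$ restricts to $c$.

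It remains to check that $Tc$ is invariant. Suppose that $S$ contains $g$, the $g_i$'s and the $gg_i$'s. If $\omega$ and $\omega g$ both lie in $\Omega_0$, then property ii) and the invariance of $c$ give
$$c(\beta(\omega,gg_0),\cdots,\beta(\omega,gg_n))=c(\beta(\omega g,g_0),\cdots,\beta(\omega g,g_n)).$$
By property i), this matches all but $\epsilon|\Omega_0|$ terms of the sum for $(gg_0,\cdots,gg_n)$ with terms of the sum for $(g_0,\cdots,g_n)$. The two values of $T_{S,\epsilon}c$ therefore differ by at most $2\epsilon\|c\|$, and they agree in the limit. \end{proof}

\begin{corollary}\label{section} If $f:F\to G$ and $q:G\to M_k$ are homomorphisms and $q\circ f$ is the inclusion, then $f^*:H^n_b(G)\to H^n_b(F)$ has a linear section that preserves the seminorm. \end{corollary}

\begin{proof} The chain map $q^*T$ is a right inverse of $f^*$, and neither map increases norms. \end{proof}

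\noindent\emph{Proof of Theorem \ref{main}.} Apply Lemma \ref{maps} and Corollary \ref{section}. The last assertion then follows from \cite{Br}, \cite{Mi} and \cite{So}.\qed

\vskip8pt
\noindent\emph{Proof of Theorem \ref{stallings}.} Let $q$ be given by Lemma \ref{maps}. Part i) is Corollary \ref{section}.

Let $\phi$ be a quasimorphism of $F$. Then $q^*T(d\phi)$ is a 2-cocycle on $G$ with norm $\|d\phi\|$. Since $H^2(G;\BR)=0$, it equals $d\phi'$ for some function $\phi':G\to\BR$. Now $d(\phi'\circ f)=d\phi$, so $\phi'\circ f-\phi$ is a homomorphism $F\to\BR$. It is the pull back of a homomorphism $G\to\BR$, and subtracting the latter from $\phi'$ proves ii).

By ii) and Remark \ref{bavard}, $|f(w)|_G\ge|w|_F$ for all $w\in[F,F]$, and the opposite inequality holds for any homomorphism. Applying this to the powers of $w$ gives iii). If $w\notin[F,F]$, then both sides of iii) are infinite.\qed

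\section{Applications}

The \emph{Gromov norm} $\|z\|$ of a real homology class $z$ is the infimum of the $\ell^1$-norms of the cycles that represent it \cite{Gr}. Let $w\in[F,F]$. In $\Fp$ it is a product of $r$ commutators, so there it bounds a surface of genus $r$. Gluing this to a surface bounded by $w$ in $F$ gives a class $z_w\in H_2(\Fp;\BR)$.

\begin{theorem}\label{norm} There is a constant $C$, depending only on $r$, such that
$$\big|\,\|z_w\|-|w|_F\big|\le C$$
for every $w\in[F,F]$ and every choice of the surfaces. If $r\ge2$, then the quotient of $H_2(\Fp;\BR)$ by the classes of norm zero is infinite dimensional. \end{theorem}

\begin{proof} The class $z_w$ is represented by $b-b'$, where $b$ is a 2-chain of $F$ and $b'$ is a 2-chain of $\Fp$, both have boundary $w$, and the norm of $b'$ is at most a constant $C$ depending only on $r$. Since $H_2(F;\BR)=0$, any chain of $F$ with boundary $w$ can serve as $b$. Hence $\|z_w\|\le|w|_F+C$. If $\phi$ is a quasimorphism of $F$ with defect at most 1, then the cocycle $q^*T(d\phi)$ has norm at most 1 and takes the value $\phi(w)$ on $b$. Hence $\|z_w\|\ge\phi(w)-C$, and the first assertion follows from Remark \ref{bavard}.

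The same computation shows that $q^*T(d\phi)$ is nonzero on some $z_w$ whenever $\phi$ is unbounded on $[F,F]$. By \cite{Ba} that is the case whenever $[d\phi]\neq0$ in $H^2_b(F)$. Since every class in $H^2_b(F)$ has this form, $H^2_b(F)$ embeds in the space of bounded linear functionals on $H_2(\Fp;\BR)$. \end{proof}

The \emph{commutator width} of a group is the supremum of the commutator lengths of the elements of its commutator subgroup. The next result shows that its finiteness for finitely generated profinite groups \cite{NS} is lost in abstract central extensions.

\begin{corollary} If $r\ge2$, then some central extension of $\Fp$ by $\BR$ has infinite commutator width. \end{corollary}

\begin{proof} Let $\phi$ be a quasimorphism of $F$ that is unbounded on $[F,F]$, and let $c(g,h)=q^*T(d\phi)(1,g,gh)$. Give $\BR\times\Fp$ the product $(s,g)(s',h)=(s+s'-c(g,h),gh)$. The first coordinate is a quasimorphism, and $w\mapsto(\phi(w),w)$ is a homomorphism on $F$. Thus a quasimorphism is unbounded on the commutator subgroup, whereas any quasimorphism is bounded on products of a bounded number of commutators. \end{proof}

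Bousfield's $H\BZ$-localization $F\to EF$ is an isomorphism on $H_1(\,\cdot\,;\BZ)$ and has $H_2(EF;\BZ)=0$. It is built from $\widehat F_{nil}$ by a transfinite tower of central extensions \cite{Bo}. While $\widehat F_{nil}$ has commutator width at most $r$, Theorem \ref{stallings} gives the following.

\begin{corollary} The map $F\to EF$ preserves $\scl$. If $r\ge2$, then $EF$ has infinite commutator width.\qed \end{corollary}

Groups with $H_2=0$ and no finiteness properties also arise from wild embeddings.

\begin{corollary} Let $n\ge4$ and let $L\subset S^n$ be the union of $r\ge2$ disjoint topologically embedded $(n-2)$-spheres, possibly wild. Then $G=\pi_1(S^n\setminus L)$ has infinite commutator width, and $H^2_b(G)$ and $H^3_b(G)$ are infinite dimensional. \end{corollary}

\begin{proof} By Alexander duality $S^n\setminus L$ is connected with $H_1=\BZ^r$ and $H_2=0$. Hence $H_2(G;\BQ)=0$. Apply Theorem \ref{stallings} to elements of $G$ that represent a basis of $H_1$. \end{proof}

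\begin{remark} Corollary \ref{section} applies to any group that maps onto $\Fp$, since the generators of $F$ can be lifted. Thus the profinite completion of any group with a nonabelian free quotient has infinite dimensional $H^2_b$ and $H^3_b$. This is a statement about the completion itself. Echtler and Kammeyer \cite{EK} showed that the bounded cohomology of a residually finite group is not determined by its profinite completion. \end{remark}

\section{Problems and conjectures}

Our proof uses in an essential way that $I(F)$ is a free module. The first case beyond that is the following.

\begin{conjecture} If $\Gamma$ is the fundamental group of a closed hyperbolic surface, then every class in $H^*_b(\Gamma)$ extends to the profinite completion of $\Gamma$ with the same seminorm. \end{conjecture}

By \cite{IIKM} the group $H_2(\widehat F_{nil};\BZ)$ is free abelian. The proof of Theorem \ref{norm} shows that many of its elements have positive Gromov norm.

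\begin{question} Does every nonzero class in $H_2(\widehat F_{nil};\BR)$ have positive Gromov norm? \end{question}

\begin{question} Is there a connected compact group with $H^2_b\neq0$? Is $H_b^2$ nonzero for the product of all finite symmetric groups? \end{question}

The map $T$ depends on an ultrafilter and on many other choices.

\begin{problem} Describe explicitly a bounded 2-cocycle on $\Fp$ whose restriction to $F$ is the coboundary of a Brooks quasimorphism. \end{problem}

\end{document}
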